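# Total variation universality for the whole spectrum of Wigner matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the joint law of all $N$ eigenvalues of a real or complex generalized Wigner matrix with that of the GOE or GUE. If the entries have piecewise smooth densities, the two laws are mutually contiguous, and their likelihood ratio is asymptotically an explicit function of traces of polynomials. For Wigner matrices it involves only $\operatorname{tr}H$, $\operatorname{tr}H^2$ and $\operatorname{tr}H^4$. In that case the total variation distance tends to zero exactly when the fourth cumulant and the diagonal variance have their Gaussian values. We also prove a four moment theorem in total variation. As applications we obtain the central limit theorem for linear statistics at the critical regularity $H^{1/2}$ conjectured by Johansson, and the second-order term of the maximum of the characteristic polynomial.

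## 1. Results

### 1.1 Setting

Let $\mathcal H$ be the space of $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices. It has the inner product $\langle A,B\rangle=\operatorname{tr}AB$ and norm $|A|$. We write $\|\cdot\|$ for operator norms. Let $(A_e)$ be the orthonormal basis consisting of the matrices $E_{aa}$, $(E_{ab}+E_{ba})/\sqrt2$ and, if $\beta=2$, $i(E_{ab}-E_{ba})/\sqrt2$, where $a<b$. Write
$$H=\theta\sum_e x_eA_e,\qquad \theta=\sqrt{2/(\beta N)},$$
and call the $x_e$ the *coordinates* of $H$. The GOE or GUE matrix $W$ has independent standard Gaussian coordinates.

We call $H$ a **generalized Wigner matrix** if:

- the $x_e$ are independent and centered, with $\mathbb Ex_e^2\ge c$ and $\mathbb E|x_e|^p\le C_p$ for all $p$;
- the two coordinates of a complex entry have equal variance;
- $\sum_b\mathbb E|H_{ab}|^2=1+r_N/N$ for all $a$, where $|r_N|\le C$.

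We call $H$ **regular** if, in addition, each $x_e$ has a piecewise smooth density $\rho_e$. This means that $\mathbb R$ splits into at most $C$ intervals of length at least $c$, inside which $|\rho_e^{(j)}|\le C_j$ for all $j\ge0$. All constants are independent of $e$ and $N$. Centered uniform, exponential and Laplace laws are allowed, as are Schwartz densities.

Put $S_{ab}=\mathbb E|H_{ab}|^2/(1+r_N/N)$. We assume that the limits
$$r=\lim r_N,\qquad Q=\lim\sum_{a,b}\operatorname{Var}|H_{ab}|^2,\qquad s_k=\lim\operatorname{tr}S^k$$
exist. This always holds along a subsequence.

Let $\rho_{\rm sc}$ be the semicircle density on $[-2,2]$, and define polynomials $T_k$ by $T_k(2\cos u)=2\cos ku$. Set
$$\xi_H(f)=\operatorname{tr}f(H)-N\!\int\! f\rho_{\rm sc},\qquad X_k(H)=\xi_H(T_k),\qquad \hat f_k=\frac1\pi\int_0^\pi f(2\cos u)\cos ku\,du .$$
It is known [LX, L] that $X(H)=(X_k(H))_{k\ge1}$ converges in law to $\Gamma_H=\bigotimes_k\mathcal N(m_k,v_k)$. Here $m_k=0$ for odd $k$, and
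$$\begin{gathered}m_2=r,\qquad m_4=Q-s_2,\qquad m_{2j}=(2/\beta-1)s_j\quad(j\ge3),\\ v_1=s_1,\qquad v_2=2Q,\qquad v_k=2ks_k/\beta\quad(k\ge3).\end{gathered}\tag{1}$$
We write $m_k^0,v_k^0$ for the values belonging to $W$.

Since $S$ is doubly stochastic with entries of order $1/N$, we have $s_k>0$ and $|s_k-1|\le C(1-c)^k$. By Kakutani's theorem, $\Gamma_H$ and $\Gamma_W$ are therefore equivalent whenever $Q>0$. This holds for regular $H$, because the densities are bounded. We put $L=d\Gamma_H/d\Gamma_W$, a product of ratios of one-dimensional Gaussian densities.

### 1.2 Statements

Let $\mu_H$ be the law on $\mathbb R^N$ of the ordered eigenvalues of $H$.

**Theorem 1.** Let $H$ be regular and let $\mathcal L_N=d\mu_H/d\mu_W$. For every bounded continuous function $\psi$ of finitely many coordinates,
$$\lim_{N\to\infty}\mathbb E\big|\mathcal L_N(W)-\psi(X(W))\big|=\int|L-\psi|\,d\Gamma_W .$$

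The right side can be made arbitrarily small. So, asymptotically, the global linear statistics carry all the non-universal information in the spectrum.

**Corollary 2.** Let $H,H'$ be regular.

1. The laws $\mu_H$ and $\mu_W$ are mutually contiguous: for any Borel sets $\mathcal A_N\subset\mathbb R^N$, $\mu_H(\mathcal A_N)\to0$ if and only if $\mu_W(\mathcal A_N)\to0$.
2. We have $d_{\rm TV}(\mu_H,\mu_{H'})\to d_{\rm TV}(\Gamma_H,\Gamma_{H'})$.
3. Suppose that the off-diagonal coordinates of $H$ have one fixed law of variance one, and the diagonal coordinates have another fixed law. Then $L$ depends only on $X_1,X_2,X_4$. Moreover, $d_{\rm TV}(\mu_H,\mu_W)\to0$ if and only if the off-diagonal fourth cumulant vanishes and $N\mathbb EH_{11}^2=2/\beta$.

When the conditions in part 3 hold, $H$ and $W$ can be coupled so that *all* their eigenvalues coincide with probability $1-o(1)$. The third moment plays no role.

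**Theorem 3 (four moment theorem in total variation).** Let $H,H'$ be regular, and suppose that their coordinates have the same moments up to order $n\ge4$. Then for every $\varepsilon>0$,
$$d_{\rm TV}(\mu_H,\mu_{H'})\le C_{n,\varepsilon}N^{-(n-3)/2+\varepsilon}.$$

**Theorem 4 (critical regularity).** Let $H$ be regular. For every real $f\in H^{1/2}(\mathbb R)$,
$$\operatorname{tr}f(H)-\mathbb E\operatorname{tr}f(W)\ \Longrightarrow\ \mathcal N\Big(\sum_{k\ge1}(m_k-m_k^0)\hat f_k,\ \sum_{k\ge1}v_k\hat f_k^2\Big).$$

The function may be unbounded and need not vanish near the edges. The regularity is optimal. Indeed $v_k\asymp k$, and in the classical identity
$$\sum_k k\hat f_k^2=\frac1{4\pi^2}\iint_{[-2,2]^2}\Big(\frac{f(x)-f(y)}{x-y}\Big)^2\frac{4-xy}{\sqrt{4-x^2}\sqrt{4-y^2}}\,dx\,dy$$
the last factor is at least $1$. So the limiting variance is finite only if $f\in H^{1/2}(-2,2)$.

**Corollary 5.** Let $H$ be regular and $0<\eta<1$. Then, in probability,
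$$\max_{\eta\le|x|\le2-\eta}\Big(\log|\det(x-H)|-N\big(\tfrac{x^2}4-\tfrac12\big)\Big)=\sqrt{\tfrac2\beta}\Big(\log N-\big(\tfrac34+o(1)\big)\log\log N\Big).$$
With any deterministic centering, this maximum is tight for $H$ if and only if it is tight for $W$.

Augeri and Zeitouni [AZ] proved the displayed formula for $W$, so both claims follow from contiguity.

Some assumption on the entry laws is necessary, since $\mu_H$ is singular when they are discrete. We do not claim that piecewise smoothness is the weakest one. Theorem 4 gives convergence in law with a deterministic centering. We do not prove convergence of moments for non-Gaussian $H$.

### 1.3 Previous results

*Universality.* Local correlation functions and finitely many gaps are known to be universal [EPRSY, TV, EY, BEYY], with quantitative rates for gaps in [Z1]. The four moment theorem of Tao and Vu [TV] concerns smooth functions of finitely many eigenvalues.

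Observables involving the whole spectrum have been treated one at a time: extreme gaps in [B, LLM], and the leading order of the maximum of the characteristic polynomial in [BLZ, L]. Corollary 5 was known for Wigner matrices with a Gaussian component of fixed size [AZ, BLZ]. A footnote in [AZ] records Bourgade's suggestion that moment matching should extend it.

For $\beta$-ensembles, whose densities are explicit, total variation comparisons after a change of variables appear in [BFG]. I know of no earlier total variation or contiguity theorem for the full spectrum of a non-Gaussian Wigner matrix.

*Linear statistics.* Johansson [J] conjectured that the CLT holds whenever the limiting variance is finite. Kopel [K] treated bounded functions for the GUE. Sosoe and Wong [SW] reached $H^{1+\varepsilon}$ for Wigner matrices. Landon and Sosoe [LS] reached $H^{1/2+\varepsilon}$, with a variance bound, for functions supported in the bulk and a class of smooth densities contained in ours. Landon's expansion [L] was designed to extend that result to generalized Wigner matrices. The preprint [Z2] treats $H^{1/2+\varepsilon}$ in the bulk for Gaussian $\beta$-ensembles. Theorem 4 appears to be new even for the GOE.

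### 1.4 Method

We do not analyze Dyson Brownian motion. Bessel's inequality bounds all derivative tensors of a bounded function after Gaussian smoothing. For a function of the spectrum, conjugation invariance turns these bounds into two facts:

- derivatives in a single entry are small (Lemma 6);
- the gradient is a smooth function of the eigenvalue (Lemma 8).

Section 4 uses the invariance again to create a Gaussian component at negligible cost.

Lemma 6 adapts the second moment computation for spiked matrices, as in [PWBM]. The use of cycles in Lemma 8 is inspired by signed cycle counts [BM]. Splitting off a smooth part of a density in order to integrate by parts follows [BC].

## 2. Quoted results

We write $Z\prec a$ if $\|Z\|_{L^p}\le C_{p,\varepsilon}N^\varepsilon a$ for all $p\ge1$ and $\varepsilon>0$. This relation is preserved by products and by maxima of polynomially many variables. It is also preserved by conditioning on an event of probability at least $N^{-1}$.

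**(A) Local law and rigidity** [EYY, EKYY]. Let $H$ be a generalized Wigner matrix with ordered eigenvalues $\lambda_i$, and let $\gamma_i$ be the $i/N$-quantile of $\rho_{\rm sc}$. Then
$$|\lambda_i-\gamma_i|\prec N^{-2/3}\min(i,N+1-i)^{-1/3}.$$
For any $D>0$ and $0<\varepsilon<1$, with probability $1-O(N^{-D})$, all entries of $(H-E-iN^{\varepsilon-1})^{-1}$ have modulus at most $2$ for all $|E|\le5$.

**(B) Smooth CLT** [LX, L]. For a generalized Wigner matrix and fixed $f\in C^2(\mathbb R)$,
$$\xi_H(f)\Rightarrow\mathcal N\Big(\sum m_k\hat f_k,\sum v_k\hat f_k^2\Big).$$

The references for (A) and (B) assume $r_N=0$. The general case follows by rescaling $H$, which adds $\frac r2\int xf'\rho_{\rm sc}=r\hat f_2$ to the mean.

**(C) Matrix Bernstein inequality** [T2], after truncation. If the coordinates of $Z\in\mathcal H$ are independent, centered, $\prec1$, and have variance at most $v$, then $\|Z\|\prec\sqrt v+N^{-1/2}$.

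**(D) Random principal submatrices** [T1]. Let $\mathcal T$ be a deterministic symmetric matrix of dimension at most $N^2$. Let $P$ be diagonal with independent Bernoulli$(\delta)$ entries. Then
$$\|P\mathcal TP\|\prec\sqrt\delta\,\|\mathcal T\|+\max_{i,j}|\mathcal T_{ij}|.$$

## 3. Gaussian smoothing of spectral functions

An **observable** is a measurable function $F:\mathcal H\to[-1,1]$ that depends only on the spectrum. For $0<t<1$ put
$$F_t(M)=\mathbb EF(\sqrt{1-t}\,M+\sqrt t\,W).$$
This is a smooth observable. Up to normalization, its derivatives at $M$ are the Hermite coefficients of the function $W\mapsto F(\sqrt{1-t}M+\sqrt tW)$. Bessel's inequality gives, for every $M$ and $k$,
$$|D^kF_t(M)|^2:=\sum_{e_1,\dots,e_k}D^kF_t(M)[A_{e_1},\dots,A_{e_k}]^2\le\frac{k!}{(t\theta^2)^k}.\tag{2}$$

### 3.1 Derivatives in one entry

**Lemma 6.** Let $(u_i)$ be an orthonormal eigenbasis of $M$, real if $\beta=1$, and put $\omega=\max_{i,a}|u_i(a)|^2$. Then
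$$|\partial_{x_e}^kF_t(M)|\le C_k(\omega/t)^{k/2}.$$

*Proof.* Let $O=\sum_i\epsilon_iu_iu_i^*$, with independent uniform signs $\epsilon_i$. Conjugation by $O$ fixes $M$ and preserves $F_t$. Hence, with $A=A_e$,
$$D^kF_t(M)[A,\dots,A]=\big\langle D^kF_t(M),\ \mathbb E(OAO)^{\otimes k}\big\rangle .$$
If $O'$ is an independent copy of $O$, then $OO'=O'O$ has the law of $O$. Therefore
$$|\mathbb E(OAO)^{\otimes k}|^2=\mathbb E\langle A,OAO\rangle^k.$$

If $A$ is supported on the indices $\{a,b\}$, then $|\langle A,OAO\rangle|\le\sum_{c,d\in\{a,b\}}|O_{cd}|^2$. By Khinchin's inequality,
$$\|O_{cd}\|_{L^{2k}}^2\le C_k\sum_i|u_i(c)|^2|u_i(d)|^2\le C_k\omega .$$
So $|\mathbb E(OAO)^{\otimes k}|\le C_k\omega^{k/2}$. Now apply Cauchy–Schwarz and (2), noting that $\partial_{x_e}$ is the derivative in the direction $\theta A$. ∎

**Proposition 7.** Let $M,M'$ be generalized Wigner matrices with the same variances. Suppose that the moments of order at most $n$ of their coordinates differ by at most $\Delta$. Then for $N^{-1}\le t<1$ and every observable $F$,
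$$|\mathbb EF_t(M)-\mathbb EF_t(M')|\le C_{n,\varepsilon}N^{2+\varepsilon}\big((Nt)^{-(n+1)/2}+\Delta\big).$$

*Proof.* Replace the coordinates one at a time. Each intermediate matrix $Z$ is a generalized Wigner matrix. Let $Z(u)$ be $Z$ with coordinate $e$ set to $u$, and let $\phi(u)=\mathbb EF_t(Z(u))$.

Take $|u|\le N^{1/4}$. With probability $1-O(N^{-D})$, the matrix $Z(u)-Z$ has at most two nonzero entries, each $O(N^{-1/4})$. By the resolvent identity, the resolvent bound in (A) then holds for $Z(u)$ with $3$ in place of $2$. Since
$$|u_i(a)|^2\le\eta\,\operatorname{Im}(Z(u)-\lambda_i-i\eta)^{-1}_{aa},$$
we get $\omega\prec N^{-1}$ for $Z(u)$.

Lemma 6 gives $|\phi^{(k)}(u)|\le C_{k,\varepsilon}N^\varepsilon(Nt)^{-k/2}$ for $|u|\le N^{1/4}$. Expand $\phi$ at $0$ to order $n$ and integrate against the two laws of the coordinate. The range $|u|>N^{1/4}$ contributes $O(N^{-D})$ for any $D$. Summing over at most $N^2$ coordinates proves the claim. ∎

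### 3.2 The gradient is smooth in the eigenvalue

We identify $\lambda\in\mathbb R^N$ with the matrix $\operatorname{diag}\lambda$.

**Lemma 8.** Fix $t\in(0,1)$ and let $N$ be large. Let $F$ be an observable and suppose $\max_i|\lambda_i-\gamma_i|\le N^{-1/2}$. Put $g_i=\partial F_t(\lambda)/\partial\lambda_i$. Then there is $h\in C^\infty[-3,3]$ such that
$$\max_i|g_i-h(\lambda_i)|\le C_tN^{-2},\qquad \|h\|_{C^j}\le C_{j,t}\quad\text{for all }j.$$
The constants do not depend on $F$, $\lambda$ or $N$.

*Proof.* By continuity and the Arzelà–Ascoli theorem, we may assume that the $\lambda_i$ are distinct. Let $g[i_1,\dots,i_k]$ be the divided difference of the data $(\lambda_{i_j},g_{i_j})$.

*Step 1: divided differences are derivatives along cycles.* By invariance, $Y(M)=\nabla F_t(M)$ commutes with $M$. Put $B_{ab}=E_{ab}+E_{ba}$. For $a<b$ take $M=\lambda+\sum_{j=a}^{b-1}u_jB_{j,j+1}$. The $(a,b)$ entry of $[M,Y]=0$ reads
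$$(\lambda_a-\lambda_b)Y_{ab}+u_aY_{a+1,b}-u_{b-1}Y_{a,b-1}=0.$$
Let $y_{ab}=\partial_{u_a}\cdots\partial_{u_{b-1}}Y_{ab}|_{u=0}$ and $y_{aa}=g_a$. Differentiating gives
$$(\lambda_a-\lambda_b)y_{ab}=y_{a,b-1}-y_{a+1,b}.$$
This is the recursion for divided differences. After relabeling, we find for distinct $i_1,\dots,i_k$ that
$$D^kF_t(\lambda)[B_{i_1i_2},B_{i_2i_3},\dots,B_{i_ki_1}]=2g[i_1,\dots,i_k].$$

For $k\ge3$, a cycle of length $k$ corresponds to $2k$ ordered tuples of vertices and to $k!$ terms in (2). Since $B_{ab}/\sqrt2$ is a basis vector, (2) implies
$$\sum_{i_1,\dots,i_k\text{ distinct}}g[i_1,\dots,i_k]^2\le k(2N/t)^k.\tag{3}$$
The case $k=1$ of (2) also gives $N^{-1}\sum g_i^2\le1/t$.

*Step 2: local polynomial approximation.* Let $I$ be an open interval of fixed length $\ell\le1$ centered in $[-2,2]$. It contains $n_I\ge cN\ell^{3/2}$ of the $\lambda_i$, where $c$ is an absolute constant. Write $\|p\|_I^2=N^{-1}\sum_{\lambda_i\in I}p(\lambda_i)^2$.

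Let $3\le k\le k_*:=\lceil\log N\rceil$. There are at least $(n_I/2)^{k-1}$ ordered tuples $J$ of $k-1$ distinct indices whose eigenvalues lie in $I$. By (3), one of them satisfies
$$\sum_{i\notin J}g[i,J]^2\le k(2N/t)^k(2/n_I)^{k-1}.$$
Let $p_k$ be the polynomial of degree at most $k-2$ that interpolates the data on $J$. Newton's formula $g_i-p_k(\lambda_i)=g[i,J]\prod_{j\in J}(\lambda_i-\lambda_j)$ gives
$$\|g-p_k\|_I^2\le\frac{2k}t\Big(\frac{4\sqrt\ell}{ct}\Big)^{k-1}\le C_t\,k\,10^{-6k},\tag{4}$$
once $\ell=\ell(t)$ is chosen small enough.

*Step 3: bounding the polynomials.* The interval $I$ contains a subinterval of length $\ell/4$ on which $\rho_{\rm sc}\ge c\sqrt\ell$. Cut it into $2k$ equal pieces. Each piece contains at least $c_tN/k$ eigenvalues.

Let $p$ have degree less than $k$. From alternate pieces choose points $z_1,\dots,z_k$ with $|p(z_j)|\le C_t\sqrt k\|p\|_I$. They satisfy $|z_i-z_j|\ge|i-j|\ell/(8k)$. Let $\mathcal D$ be the complex disc of radius $\ell$ about the center of $I$. Lagrange interpolation gives
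$$\sup_{\mathcal D}|p|\le\frac{(32k)^{k-1}}{(k-1)!}\max_j|p(z_j)|\le C_t\sqrt k\,100^k\|p\|_I .$$
Together with (4), this shows that $\sup_{\mathcal D}|p_3|\le C_t$ and $\sup_{\mathcal D}|p_{k+1}-p_k|\le C_tk10^{-k}$.

Thus $p_{k_*}$ is bounded by $C_t$ on $\mathcal D$, and Cauchy's estimates bound all its derivatives on $I$. By (4), $|g_i-p_{k_*}(\lambda_i)|\le C_tN^{-2}$ whenever $\lambda_i\in I$. Finally, cover $[-2,2]$ by finitely many such intervals and combine the polynomials using a fixed partition of unity. ∎

### 3.3 Reduction to finitely many traces

Put $J_N=[-2-N^{-1/2},2+N^{-1/2}]$. For $A\ge1$, let $\mathcal G_A$ be the set of $\lambda\in\mathbb R^N$ such that
$$\max_i|\lambda_i-\gamma_i|\le N^{-1/2},\qquad \sum_i(\lambda_i-\gamma_i)^2\le N^{-1/2},\qquad |\xi_\lambda(f)|\le A\|f\|_{C^4(J_N)}\ \text{ for all }f.$$

**Lemma 9.** For every generalized Wigner matrix $Z$, we have $\lim_{A\to\infty}\limsup_N\mu_Z(\mathcal G_A^c)=0$.

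*Proof.* The first two conditions follow from (A).

For the third, let $(f_j)_{j\ge1}$ be the real trigonometric system of period $2\pi$. Let $\omega_j$ be independent standard Gaussians, independent of $Z$. The function $f=\sum j^{-4}\omega_jf_j$ is almost surely $C^2$. By (B), $\xi_Z(f)$ is tight for almost every $\omega$. By dominated convergence, it is tight under the joint law.

Given $Z$, the variable $\xi_Z(f)$ is a centered Gaussian with variance $V_N=\sum j^{-8}\xi_Z(f_j)^2$. Hence $V_N$ is tight.

Every function in the unit ball of $C^4(J_N)$ extends to a periodic function $\sum a_jf_j$ with $\sum j^8a_j^2\le C$. Cauchy–Schwarz completes the proof. ∎

**Proposition 10.** Fix $t\in(0,1)$, $\varepsilon>0$ and a generalized Wigner matrix $M$. There are $K$ and $C$ such that the following holds for large $N$. For every observable $F$ there is a $C$-Lipschitz function $\phi:\mathbb R^K\to[-1,1]$ with
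$$\mathbb E\big|F_t(Z)-\phi(X_1(Z),\dots,X_K(Z))\big|\le\varepsilon\qquad\text{for both }Z=M\text{ and }Z=W.$$

*Proof.* Let $\lambda,\lambda'\in\mathcal G_A$. Apply the mean value theorem to $F_t$ on the segment joining them, and apply Lemma 8 at the intermediate point. Let $f(x)=\int_0^xh$. Since $|\lambda-\lambda'|^2\le4N^{-1/2}$,
$$F_t(\lambda)-F_t(\lambda')=\sum_i\big(f(\lambda_i)-f(\lambda_i')\big)+O_t(N^{-1/2}).$$

All derivatives of $f$ are uniformly bounded, so $|\hat f_k|\le C_{j,t}k^{-j}$ for every $j$. The Chebyshev truncation $f_K$ of degree $K$ therefore satisfies $\|f-f_K\|_{C^4[-2,2]}\le C_t/K$. For fixed $K$ and large $N$, the same bound holds on $J_N$ with twice the constant, since the fifth derivatives are bounded by $C_{t,K}$. Thus
$$|F_t(\lambda)-F_t(\lambda')|\le C_t\sum_{k\le K}|X_k(\lambda)-X_k(\lambda')|+C_tA/K .$$

Let $\phi(x)$ be the truncation to $[-1,1]$ of
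$$\inf_{\lambda'\in\mathcal G_A}\Big(F_t(\lambda')+C_t\sum_{k\le K}|x_k-X_k(\lambda')|\Big).$$
Then $|F_t-\phi\circ X|\le C_tA/K$ on $\mathcal G_A$. Choose $A$ by Lemma 9, and then choose $K$. ∎

## 4. Creating a Gaussian component

In this section $g,g'$ denote independent standard Gaussians. For a polynomial $p$, $\|p\|$ is the Euclidean norm of its coefficient vector.

**Lemma 11.** Let $Y$ be a real random variable with $\mathbb E|Y|^{2d+2}\le B$. Suppose that $\mathbb Ep(Y)^2\ge\kappa\|p\|^2$ whenever $\deg p\le d$. If $0<\tau\le c(d,B)\kappa$, there is a random variable $Y'$ such that:

- $Y'+\sqrt\tau g$ and $Y$ have the same moments up to order $2d+1$;
- $\mathbb Ep(Y')^2\ge\frac\kappa2\|p\|^2$ whenever $\deg p\le d$;
- $|Y'|\le C(d,B)/\kappa$, and $|Y'|\le3$ if $|Y|\le1$.

If $Y$ has a density bounded by $B$, the hypothesis on polynomials holds with some $\kappa=\kappa(d,B)>0$.

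*Proof.* On polynomials of degree at most $2d+1$, define $\Lambda(p)=\mathbb E(e^{-\tau\partial^2/2}p)(Y)$. Then $|\Lambda(p)-\mathbb Ep(Y)|\le C\tau\|p\|$. So, for $\deg p\le d$,
$$\Lambda(p^2)\ge\tfrac12\mathbb Ep(Y)^2,\qquad|\Lambda(xp^2)|\le\mathbb E\big[(|Y|+\tfrac12)p(Y)^2\big].$$
By the first inequality, Gauss quadrature represents $\Lambda$ by a probability measure with $d+1$ atoms. Let $Y'$ have this law. Then
$$\mathbb Ep(Y'+\sqrt\tau g)=\Lambda(e^{\tau\partial^2/2}p)=\mathbb Ep(Y).$$
Each atom equals $\Lambda(xl^2)/\Lambda(l^2)$, where $l$ is its Lagrange polynomial. This gives the bounds on $|Y'|$.

The last claim follows by compactness, since weak limits of laws with density at most $B$ have no atoms. ∎

**Proposition 12.** Let $H$ be regular. Fix $n\ge2$, $D>0$ and $0<\varepsilon<1$, and put $t=N^{-\varepsilon}$. For large $N$ there is a generalized Wigner matrix $M$, independent of $W$, such that $\tilde H=\sqrt{1-t}M+\sqrt tW$ satisfies
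$$d_{\rm TV}(\mu_H,\mu_{\tilde H})\le N^{-D}.$$
The coordinates of $H$ and $\tilde H$ have equal variances, and their moments of order at most $n$ differ by at most $N^{-D}$.

For smooth densities, the reverse heat flow [EPRSY] gives approximations of this kind for the matrices themselves. That is impossible when the densities have jumps, so the proof must use conjugation invariance.

*Proof.* Put $\delta=t^{1/12}$, $\sigma=\delta^4$ and $\ell=\delta^5$. Thus $\sqrt t\ll\ell\ll\sigma$. The construction involves large fixed integers $L_0,d,J$, chosen in this order. We call a quantity *negligible* if these choices make it $O(N^{-D'})$ for any prescribed $D'$.

*Step 1: splitting the density.* Fix a coordinate $x$ with density $\rho$, and put
$$\underline\rho(u)=\mathbf 1_{|u|\le1/\delta}\inf_{|a|\le\delta^3}\rho(u+a).$$
Regularity gives $\int\underline\rho\ge1-C\delta^2$. Let $y$ have density proportional to $\underline\rho$. Let $\rho_0$ be the density of $y+\sigma g$ conditioned on $|g|\le1/\delta$. Then $(1-\delta)\rho_0\le(1-\delta/2)\rho$. Hence
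$$\rho=(1-\delta)\rho_0+\delta\rho_1,\qquad \rho/2\le\rho_1\le\rho/\delta,$$
for a probability density $\rho_1$.

Take $z\sim\rho_1$ and $b\sim\text{Bernoulli}(\delta)$, with all variables independent. Then $z\prec1$. The variable
$$x^\circ=(1-b)(y+\sigma g)+bz$$
differs negligibly from $x$, both in total variation and in every fixed moment.

*Step 2: local moment matching.* Partition $\mathbb R$ into intervals $I$ with lengths in $[\ell/2,\ell]$, inside which $\rho$ is smooth. Taylor's theorem and the equivalence of norms on polynomials give
$$\sup_I\rho\le C_{L_0}\Big(\ell^{-1}\int_I\rho+\ell^{L_0}\Big).$$
Call $I$ *heavy* if $\int_I\rho\ge\ell^{L_0+1}$. The other intervals have total $\rho$-mass $O(\ell^{L_0-1})$. To see this, count those meeting $[-1/\ell,1/\ell]$ and use the moment bounds outside.

On a heavy interval, the normalized restriction of $\rho$, rescaled to $[0,1]$, has bounded density. The normalized restriction of $\rho_1$ is at least $\delta/2$ times as large. So Lemma 11 applies to the rescaled law of $z$ given $z\in I$, with $\kappa=c\delta$ and $\tau=t/|I|^2\le4\delta^2$.

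We obtain $z'$ with $|z'-z|\le4\ell$ such that, given $z\in I$, the variables $z$ and $z^*=z'+\sqrt tg'$ have the same moments up to order $2d+1$. On the remaining intervals put $z'=z$. Define
$$x^*=(1-b)(y+\sigma g)+bz^*.$$
Its moments up to order $n$ differ negligibly from those of $x$. Since $t\le\sigma^2$, it has the law of $x''+\sqrt tg$, where $x''$ has uniformly bounded moments.

Let $H^\circ$ and $H^*$ be the matrices with independent coordinates of these two kinds. We show that $\mathbb EF(H)-\mathbb EF(H^*)$ is negligible, uniformly over observables $F$.

For $|a|\le1$ we have $d_{\rm TV}(x,x+a)\le C\sqrt{|a|}$ and $d_{\rm TV}(x^*,x^*+a)\le|a|/\sqrt t$. So we may replace $F$ by $\mathbb EF(\cdot+N^{-B}W)$, with $B$ a large constant. We may therefore assume that $F$ is smooth and $|DF|\le N^{B+1}$. The integer $J$ is chosen after $B$.

We pass from $H^\circ$ to $H^*$ one coordinate at a time. Fix $e$ and an intermediate matrix. Let $Z(u)$ be that matrix with coordinate $e$ set to $u$. Put $\phi(u)=\mathbb EF(Z(u))$ and $U=N^{1/4}$.

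*Step 3: moving a derivative onto the Gaussian coordinates.* For $Z\in\mathcal H$, define a symmetric operator on $\mathcal H$ by
$$\mathcal T_ZA=A-\tfrac12[Z,[Z,A]]=ZAZ-\tfrac12\big((Z^2-1)A+A(Z^2-1)\big).$$
The double commutator is tangent to the conjugation orbit of $Z$. Hence
$$DF(Z)[A]=DF(Z)[\mathcal T_ZA].\tag{5}$$

Let $P$ be the orthogonal projection onto the span of $A_e$ and those $A_{e'}$ with $b_{e'}=1$. We claim that
$$\sup_{|u|\le U}\|Z(u)\|\prec1,\qquad\sup_{|u|\le U}\|P\mathcal T_{Z(u)}P\|\prec\sqrt\delta.\tag{6}$$

Let $Z^0$ have coordinates $y_{e'}+\sigma g_{e'}-\mathbb Ey_{e'}$. It is independent of $P$. Apart from coordinate $e$, the coordinates of $Z(u)-Z^0$ are independent and $\prec1$. Their means are negligible and their variances are $\prec\delta$. So (C) gives $\|Z^0\|\prec1$ and $\sup_u\|Z(u)-Z^0\|\prec\sqrt\delta$. It remains to bound $P\mathcal T_{Z^0}P$.

The row sums of the variances of $Z^0$ differ from $1$ by an amount $\prec\sqrt\delta$. Rosenthal's inequality then gives $\max_{a,b}|((Z^0)^2-1)_{ab}|\prec\sqrt\delta$. Also $\max_{a,b}|Z^0_{ab}|\prec N^{-1/2}$. Hence all entries of $\mathcal T_{Z^0}$ in the basis $(A_{e'})$ are $\prec\sqrt\delta$. The law of $P$ is that of a Bernoulli projection conditioned on an event of probability $\delta$. Applying (D) conditionally on $Z^0$ proves (6).

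Write $\mathcal T=\mathcal T_{Z(u)}$. Applying (5) $J$ times gives
$$DF[A_e]=DF[V]+DF[(P\mathcal TP)^JA_e],\qquad V=(1-P)\mathcal T\sum_{j=0}^{J-1}(P\mathcal TP)^jA_e.$$
By (6), $\sup_u|V|\prec1$. The matrix $V=\sum V_{e'}A_{e'}$ involves only coordinates of the form $y_{e'}+\sigma g_{e'}$. Consequently,
$$\partial_uF(Z(u))=\sigma^{-1}\sum_{e'}V_{e'}\,\partial_{g_{e'}}F(Z(u))+\mathcal R,\qquad\mathcal R\prec N^{B+1}\delta^{J/2}.\tag{7}$$

*Step 4: integration by parts.* Condition on everything except these Gaussian variables $g_{e'}$. Then $V$ is a polynomial in $(u,g)$ of degree at most $2J$. Define
$$\chi_0=1,\qquad\chi_{j+1}=\partial_u\chi_j+\sigma^{-1}\sum_{e'}(g_{e'}-\partial_{g_{e'}})(\chi_jV_{e'}).$$
The degree of $\chi_j$ is bounded in terms of $j$ and $J$. For polynomials of bounded degree we have three dimension-free estimates:

- $\sup_{|u|\le U}\|\partial_u\chi\|_{L^2(g)}\le C\sup_{|u|\le U}\|\chi\|_{L^2(g)}$, by Markov's polynomial inequality;
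- $\|\chi\|_{L^4(g)}\le C\|\chi\|_{L^2(g)}$, by hypercontractivity;
- $\|\sum(g_{e'}-\partial_{g_{e'}})Y_{e'}\|_{L^2(g)}^2\le\|Y\|_{L^2(g)}^2+\|\nabla Y\|_{L^2(g)}^2\le C\|Y\|_{L^2(g)}^2$ for vector-valued $Y$, by Gaussian integration by parts and the Hermite expansion.

It follows that
$$\sup_u\|\chi_{j+1}\|_{L^2(g)}\le C\Big(1+\sigma^{-1}\sup_u\|V\|_{L^4(g)}\Big)\sup_u\|\chi_j\|_{L^2(g)} .$$
Hence $\sup_u\|\chi_j\|_{L^2(g)}\prec\sigma^{-j}$. The constants depend on $J$, but the exponent does not.

Put $\phi_j(u)=\mathbb E[F(Z(u))\chi_j]$ and $k=2d+2$. Then $\phi_0=\phi$, and $|\phi_j|\le CN\sigma^{-j}$ on $[-U,U]$. By (7) and Gaussian integration by parts,
$$\phi_j'-\phi_{j+1}=\mathbb E[\mathcal R\chi_j].$$
For $j<k$ this is negligible once $J$ is large. Integrating $k$ times, we get for $u,u_0\in[-U,U]$
$$\Big|\phi(u)-\sum_{j<k}\phi_j(u_0)\frac{(u-u_0)^j}{j!}\Big|\le CN\Big(\frac{|u-u_0|}\sigma\Big)^k+\text{negligible}.\tag{8}$$

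*Step 5: conclusion.* Replacing coordinate $e$ changes the expectation of $F$ by $\delta\,\mathbb E[\phi(z^*)-\phi(z)]$. Outside an event of negligible probability, $z$ lies in a heavy interval $I\subset[-U/2,U/2]$. Condition on $I$ and apply (8) with $u_0\in I$. The event $|z^*|>U$ contributes negligibly. The polynomial has the same expectation at $z$ and at $z^*$. The remaining error is $O(N(\ell/\sigma)^k)=O(N\delta^k)$, which is negligible. Summing over $e$ shows that $d_{\rm TV}(\mu_H,\mu_{H^*})$ is negligible.

Finally, apply to each $x_e''$ an affine map, negligibly close to the identity, so that it has mean $0$ and variance $\operatorname{Var}x_e-t$. Because of the Gaussian summand, this changes the law of $x_e''+\sqrt tg$ negligibly in total variation and in moments. Let $M$ have coordinates $x_e''/\sqrt{1-t}$. Their variances are $(\operatorname{Var}x_e-t)/(1-t)$, so $M$ is a generalized Wigner matrix. ∎

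**Proof of Theorem 3.** Apply Proposition 12 to $H$ and $H'$, with the same $t=N^{-\varepsilon}$ and a large $D$. The resulting matrices $M,M'$ have the same variances. Their moments up to order $n$ differ by $O(N^{-D})$, because removing the Gaussian summand is a bounded linear operation on moments. Proposition 7 gives
$$d_{\rm TV}(\mu_H,\mu_{H'})\le CN^{2+\varepsilon}N^{-(1-\varepsilon)(n+1)/2}.$$
Since $\varepsilon$ is arbitrary, the theorem follows. ∎

## 5. The likelihood ratio

**Proof of Theorem 1.** Apply Lemma 11 to each coordinate of $H$, with $d=2$ and a small constant $\tau=t$. Let $M$ have coordinates $Y'/\sqrt{1-t}$. Then $M$ is a generalized Wigner matrix, and $\sqrt{1-t}M+\sqrt tW$ is regular and matches four moments with $H$. By Theorem 3,
$$\mathbb EF(H)=\mathbb EF_t(M)+o(1)\tag{9}$$
uniformly over observables.

It suffices to show that, for each $\varepsilon>0$, every subsequence has a further subsequence along which the theorem holds up to an error $8\varepsilon$. So we may assume that the parameters of $M$ converge. The second property in Lemma 11 shows that the value of $Q$ for $M$ is positive. Hence $\Gamma_M\ll\Gamma_W$.

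Choose a bounded Lipschitz function $R$ of finitely many coordinates with
$$\|R-d\Gamma_M/d\Gamma_W\|_{L^1(\Gamma_W)}\le\varepsilon.$$
We use Proposition 10 with accuracy $\varepsilon/(1+\|R\|_\infty)$. Applied to $F$, it gives a function $\phi$. Applied to a multiple of $R\circ X$, it gives a function $\psi_N$ with
$$\mathbb E|(R\circ X)_t(W)-\psi_N(X(W))|\le\varepsilon.$$
These functions depend on a fixed number of coordinates and are uniformly bounded and Lipschitz. Convergence in law is uniform over such a family.

In the following chain, each $\approx$ has error at most $\varepsilon+o(1)$, uniformly in $F$:
$$\begin{aligned}\mathbb EF_t(M)&\approx\int\phi\,d\Gamma_M\approx\int\phi R\,d\Gamma_W\approx\mathbb E[F_t(W)R(X(W))]\\&=\mathbb E[F(W)(R\circ X)_t(W)]\approx\mathbb E[F(W)\psi_N(X(W))].\end{aligned}$$
The equality holds because $F\mapsto F_t$ is symmetric with respect to the law of $W$. Use (9) and take the supremum over $F$ to obtain
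$$\mathbb E|\mathcal L_N(W)-\psi_N(X(W))|\le4\varepsilon+o(1).\tag{10}$$

Along a subsequence, $\psi_N$ converges locally uniformly to a bounded continuous function $\psi_\infty$. By tightness of $X(W)$, (10) holds with $\psi_\infty$ in place of $\psi_N$.

Now test (10) against $h(X(W))$, where $h$ is a continuous function of finitely many coordinates with $|h|\le1$. Since $\mathbb E[\mathcal L_N(W)h(X(W))]=\mathbb Eh(X(H))\to\int hL\,d\Gamma_W$, we obtain
$$\|L-\psi_\infty\|_{L^1(\Gamma_W)}\le4\varepsilon.$$
Finally, $\mathbb E|\psi_\infty-\psi|(X(W))\to\|\psi_\infty-\psi\|_{L^1(\Gamma_W)}$. The triangle inequality gives the theorem up to $8\varepsilon$. ∎

**Proof of Corollary 2.** For any $\psi$ as in Theorem 1,
$$\mu_H(\mathcal A_N)\le\|\psi\|_\infty\,\mu_W(\mathcal A_N)+\|L-\psi\|_{L^1(\Gamma_W)}+o(1).\tag{11}$$
This proves one direction of contiguity.

Theorem 1 also shows that $\mathcal L_N(W)$ converges in law to $L$, which is almost surely positive. For every $\eta>0$ we have $\mu_W(\mathcal A_N)\le\mu_W(\mathcal L_N\le\eta)+\mu_H(\mathcal A_N)/\eta$. This proves the other direction.

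Part 2 follows by approximating both limiting likelihood ratios by functions $\psi$.

In part 3 we have $s_k=1$ for $k\ge2$, $s_1=N\mathbb EH_{11}^2$ and $r=s_1-1$. Also, $Q-2/\beta$ is a positive multiple of the fourth cumulant. The claims now follow from (1) and part 2. ∎

## 6. Linear statistics at critical regularity

Put $[f]^2=\iint_{\mathbb R^2}\big(\frac{f(x)-f(y)}{x-y}\big)^2dx\,dy$. By contiguity, we only need a variance bound for the Gaussian ensembles.

**Proposition 13.** For $\beta=1,2$, all $N\ge2$ and all $f\in H^{1/2}(\mathbb R)$,
$$\operatorname{Var}\operatorname{tr}f(W)\le C[f]^2.$$

*Proof.* For fixed $N$ the eigenvalue density is bounded, so by approximation we may take $f\in C_c^\infty$. The notation in this proof is local.

*Step 1: Hermite functions.* Let $\psi_k$ be the orthonormal Hermite functions with Gaussian factor $e^{-Nx^2/4}$. With $a_k=\sqrt{k/N}$,
$$x\psi_k=a_k\psi_{k-1}+a_{k+1}\psi_{k+1},\qquad\psi_k'=\tfrac N2(a_k\psi_{k-1}-a_{k+1}\psi_{k+1}).$$
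Put $p=\psi_N+\psi_{N-1}$, $q=\psi_N-\psi_{N-1}$ and $\Pi(x,y)=\sum_{k<N}\psi_k(x)\psi_k(y)$. The recurrences and the Christoffel–Darboux formula give
$$p'=-\tfrac N2(2+x)q,\qquad q'=\tfrac N2(2-x)p,\qquad2(x-y)\Pi(x,y)=q(x)p(y)-p(x)q(y).\tag{12}$$

Let $\bar x$ be the point of $[-2,2]$ nearest to $x$, and set
$$\kappa_\pm(x)=2\mp\bar x+N^{-2/3},\qquad\zeta(x)=1+N^{2/3}|x-\bar x|,\qquad h=(\kappa_+/\kappa_-)^{1/4}.$$
Note that $|2\mp x|\le\kappa_\pm\zeta$. The classical bounds for Hermite functions [AW] imply
$$|\psi_N|+|\psi_{N-1}|\le C(\kappa_+\kappa_-)^{-1/4}\zeta^{-4}.$$

By (12), the function $\mathcal E=(2-x)p^2+(2+x)q^2$ satisfies $\mathcal E'=q^2-p^2$. Integrating from $+\infty$ gives $|\mathcal E|\le C\kappa_+^{1/2}\zeta^{-7}$ for $x\ge0$. The same bound follows for $q^2$ there. Since $|p(x)|=|q(-x)|$, we obtain on all of $\mathbb R$
$$|q|\le Ch\zeta^{-3},\qquad|p|\le Ch^{-1}\zeta^{-3}.\tag{13}$$

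Put $R=h(x)/h(y)$. By (12) and (13), the kernel $K=\Pi$ satisfies
$$(x-y)^2|K(x,y)K(y,x)|\le\frac{C(R^2+R^{-2})}{\zeta(x)\zeta(y)}.\tag{14}$$

*Step 2: (14) implies the variance bound.* For a determinantal process whose kernel $K$ is a finite-rank projection, not necessarily orthogonal,
$$\operatorname{Var}\sum_if(x_i)=\frac12\iint(f(x)-f(y))^2K(x,y)K(y,x)\,dx\,dy .$$
Change variables to $z=(2-x)/(2+x)$ and $z'=(2-y)/(2+y)$. This Möbius map preserves $dx\,dy/(x-y)^2$. Within a factor $C\zeta(x)$, the number $h(x)^4$ equals $|z|$ truncated to $[N^{-2/3},N^{2/3}]$. So the right side of (14) is at most $C(|z/z'|^{1/2}+|z'/z|^{1/2})$. It suffices to prove, for any function $f$ of $z$, that
$$\iint\Big(\frac{f(z)-f(z')}{z-z'}\Big)^2\Big|\frac z{z'}\Big|^{1/2}dz\,dz'\le C[f]^2.$$

The region $|z|\le4|z'|$ is immediate. For the rest, let $d_{jk}$ be the root mean square of $f(z)-f(z')$ over $2^j\le|z|<2^{j+1}$ and $2^k\le|z'|<2^{k+1}$. Then $\sum_ld_{l,l+1}^2\le C[f]^2$. The triangle inequality gives $d_{jk}^2\le(j-k)\sum_{k\le l<j}d_{l,l+1}^2$ for $j>k$. So the region $|z|>4|z'|$ contributes at most
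$$C\sum_{j>k}2^{-(j-k)/2}d_{jk}^2\le C[f]^2.$$
The GUE is determinantal with kernel $\Pi$, so the case $\beta=2$ is proved.

*Step 3: reducing the GOE to a determinantal process.* Superimpose two independent GOE spectra and order the points as $y_1<x_1<\dots<y_N<x_N$. By the superposition identity in [FR], their density is proportional to
$$\Delta(x)\Delta(y)\prod_ie^{-N(x_i^2+y_i^2)/4},$$
where $\Delta$ is the Vandermonde determinant. By symmetry, $\{-y_i\}$ has the law of $\{x_i\}$. Also,
$$\operatorname{Var}\operatorname{tr}f(W)\le\operatorname{Var}\sum f(x_i)+\operatorname{Var}\sum f(y_i).$$
So it suffices to treat the $x_i$.

Integrating out the $y_i$ gives a density proportional to $\det[\psi_j(x_i)]\det[\int_{-\infty}^{x_i}\psi_j]$, with $0\le j<N$. This is a biorthogonal ensemble, so it is determinantal with a projection kernel [Bo]. The functions in the second determinant span the same space as $\psi_0,\dots,\psi_{N-2}$ and $\Psi(x)=\int_{-\infty}^x\psi_0$. With $c_k=\int\psi_k\Psi$, the kernel is therefore
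$$K(x,y)=\Pi(x,y)+\psi_{N-1}(x)b(y),\qquad b=\frac1{c_{N-1}}\Big(\Psi-\sum_{k<N}c_k\psi_k\Big).$$

Integration by parts gives $c_0=\sqrt{2\pi/N}$, $c_1=2/\sqrt N$, and $a_{k+1}c_{k+1}=a_kc_{k-1}$ for $k\ge1$. Hence $c_k>0$ and $c_k^2=\frac4N\int_0^{\pi/2}\sin^ku\,du$. In particular, $c_N/c_{N-1}=1+O(1/N)$.

The function $b'$ lies in the span of $\psi_0,\dots,\psi_N$. Computing its coefficients by parts gives
$$b'=\frac N2\Big(\psi_N+\frac{c_N}{c_{N-1}}\psi_{N-1}\Big)=\frac N2p+\alpha_N\psi_{N-1},\qquad|\alpha_N|\le C,\qquad b(-\infty)=0.\tag{15}$$

*Step 4: estimating $b$.* Put $w(y)=(2-y)b(y)-q(y)$. We claim that
$$|b|\le Ch/\kappa_+,\qquad|w|\le CN^{-1/3}\kappa_+^{-1/4}\zeta.\tag{16}$$

First, the integral of $q$ over any interval is $O(N^{-1/2})$. To the left of $-2+N^{-2/3}$ this follows from (13). To the right, write $q=-2p'/(N(2+x))$, integrate by parts and use (13). By parity, the same bound holds for $p$, and hence for $\psi_{N-1}$.

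Let $y\le y_0:=2-N^{-2/3}$. Since $\frac N2p=q'/(2-x)$, (15) gives
$$b(y)=\frac{q(y)}{2-y}-\int_{-\infty}^y\frac{q(x)}{(2-x)^2}dx+O(N^{-1/2}).$$
The part of the integral with $x\le0$ is $O(N^{-1/2})$, by the second mean value theorem. On $[0,y]$, the integration by parts just used gives $O(N^{-1}\kappa_+(y)^{-9/4})$. Both errors are $O(N^{-1/3}\kappa_+(y)^{-5/4})$. This proves (16) for $y\le y_0$.

For $y\ge y_0$, (13) and (15) give $|b(y)|\le|b(y_0)|+CN^{1/2}\le CN^{1/2}$. Since $\kappa_+\asymp N^{-2/3}$ there, (16) follows in this range too.

*Step 5: proof of (14) for $K$.* From (12) and $\psi_{N-1}=(p-q)/2$,
$$2(x-y)K(x,y)=q(x)p(y)+p(x)w(y)-(2-x)p(x)b(y)-(x-y)q(x)b(y).$$
Put $G=(\kappa_+(x)/\kappa_+(y))^{1/2}$. By (13) and (16), the four terms are bounded by $C\zeta(y)\zeta(x)^{-2}$ times, respectively,
$$R,\qquad G/R,\qquad G^2/R,\qquad G(R+1/R).$$
For the second term we used $N^{-1/3}\le\kappa_+(x)^{1/2}$. For the fourth we used $4(x-y)=(2+x)(2-y)-(2-x)(2+y)$.

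If $y\le0$ then $G\le C$. If $y\ge0$ then $G\le CR^2$. So $G\le C(1+R^2)$, and exchanging $x$ and $y$ gives $G^{-1}\le C(1+R^{-2})$. Therefore
$$|(x-y)K(x,y)|\le C\,G\,(R+1/R)\,\zeta(y)\zeta(x)^{-2}.$$
Multiply this by the same bound with $x$ and $y$ exchanged. The factors $G$ cancel and (14) follows. Step 2 now completes the proof. ∎

**Proof of Theorem 4.** First let $f\in C_c^\infty$. By (B) and Proposition 13, $\xi_W(f)$ converges in law and has bounded variance. So its mean converges to $\sum m_k^0\hat f_k$, and the theorem for $f$ follows from (B). Fatou's lemma also gives
$$\sum v_k^0\hat f_k^2\le C[f]^2.$$
Each $\hat f_k$ is continuous on $H^{1/2}\subset L^3$, so this inequality extends to $H^{1/2}$. Since $v_k\le Cv_k^0$ and $m_k-m_k^0$ decays exponentially, the limiting mean and variance in Theorem 4 are continuous on $H^{1/2}$.

For general $f$, choose $f_j\in C_c^\infty$ with $f_j\to f$ in $H^{1/2}$. For a matrix $Z$ put
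$$\mathcal R_j(Z)=\operatorname{tr}(f-f_j)(Z)-\mathbb E\operatorname{tr}(f-f_j)(W).$$
Proposition 13 gives $\mathbb P(|\mathcal R_j(W)|>\eta)\le C[f-f_j]^2/\eta^2$, uniformly in $N$. By (11), for every $\eta>0$,
$$\lim_{j\to\infty}\limsup_{N\to\infty}\mathbb P(|\mathcal R_j(H)|>\eta)=0.$$
The theorem for $f$ now follows from the theorem for the $f_j$. ∎
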